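\documentclass[a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{NaC}{Notation and Convention}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\id}{id}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
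\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}

\title[The BG type inequality on product threefolds]
{The Bogomolov--Gieseker type inequality on arbitrary product threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Bogomolov--Gieseker type inequality conjectured by Bayer,
Macr\`i and Toda holds, without any correction term, on the product of an
arbitrary smooth projective surface and an arbitrary smooth projective curve.
The polarization and the $B$-field are arbitrary as well. The statement does
not extend to Zariski locally trivial fibrations over curves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and results}
On a surface, stability conditions in the sense of Bridgeland \cite{bri07} are
obtained by tilting the category of coherent sheaves once \cite{bri08, ab13}.
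On a threefold, Bayer, Macr\`i and Toda \cite{bmt14} tilt a second time. The
outcome is a stability condition provided that tilt-semistable objects obey a
Bogomolov--Gieseker (BG) type inequality for $\ch_3$. We refer to their
prediction, Conjecture \ref{conj} below, as the original BG inequality
conjecture. It has been proved for Fano threefolds of Picard rank one
\cite{mac14, li19} and for Abelian threefolds \cite{mp, bms16}, among others.
It fails for the blow-up of $\bP^3$ at a point \cite{sch17}, and more generally
when a divisor can be contracted to a point \cite{ms19}.

There has been much recent progress for arbitrary threefolds. Li \cite{li26}
constructed stability conditions on every smooth projective variety, and Cheng
and Feyzbakhsh \cite{cf26} related them to the double tilt. Li, Liu, Perry and
Zhao \cite{llpz26} proved the BG type inequality up to an error term depending
on the polarized variety; see also \cite{oai26} for large volume. These results
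leave open the question of which threefolds satisfy the original inequality.

For products, the answer was known for special factors. Koseki \cite{kos17}
proved the conjecture for the product of $\bP^1$ with an Abelian surface, and
for the product of $\bP^2$ or $\bP^1\times\bP^1$ with an elliptic curve. He
later treated threefolds with nef tangent bundle \cite{kos18}, and some toric
cases are in \cite{bmsz17}. Sun \cite{sun19} proved it for a product of three
curves of the same genus, polarized by divisors of equal degree on the factors.
These proofs use Frobenius-type morphisms and need the tilt-stability of
certain auxiliary bundles. As noted in \cite{kos17}, a negative curve on a toric
surface factor already obstructs the argument there. Y.~Liu \cite{liu21}
constructed stability conditions on any product of a surface and a curve, by a
route that bypasses the conjecture.

We settle the conjecture for all products.

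\begin{thm}\label{intro thm}
Let $S$ be any smooth projective surface and $C$ any smooth projective curve.
Then $S\times C$ satisfies the original BG inequality conjecture, for every
ample divisor and every real $B$-field.
\end{thm}

The precise statement is Theorem \ref{main}. The ample divisor and the
$B$-field need not be sums of classes pulled back from $S$ and $C$. On
$C\times C\times C$, for example, they may involve all three diagonals. The
conjecture descends along finite \'etale covers by
\cite[Proposition 6.1]{bms16}, so together with \cite{bmt14} we obtain:

\begin{cor}
Let $Y$ be a smooth projective threefold with a finite \'etale cover of the form
$S\times C$. Then $Y$ satisfies the original BG inequality conjecture. For all
$\omega,B\in\NS(Y)_\bQ$ with $\omega$ ample, the double-tilted heart of
\cite{bmt14} and the central charge $-\int_Ye^{-B-i\omega}\ch$ form a stability
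condition on $Y$.
\end{cor}

One cannot replace the product by a Zariski locally trivial fibration. For
$\bP^1$-bundles over surfaces this is shown by the example of \cite{sch17}. For
surface bundles over curves we give an example in Appendix \ref{app}.

\subsection{Strategy of the proof of the main theorem}
We regard an object on $X=S\times C$ as a family of objects on $S$. The proof
has two main steps.

The first is an inequality for families of Bridgeland semistable objects on $S$
(Theorem \ref{positivity}). For classes of product type it is the Positivity
Lemma of Bayer and Macr\`i \cite{bm14}. For a general polarization we let the
stability condition on $S$ move in the upper half plane. The quantity to be
estimated then becomes a superharmonic function. We control it on walls by
induction on the discriminant, as in \cite{bmt14, bms16}, and near the real
axis by the Positivity Lemma. The minimum principle gives the inequality.

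The second step compares tilt-stability with stability along the fibers. Up to
a sheaf supported on fibers, a tilt-semistable object of slope zero lies in the
relative heart of Abramovich and Polishchuk \cite{ap06} and is semistable there
too (Proposition \ref{comparison}). This rests on the classical Bogomolov
inequality for a segment of polarizations.

The two steps are combined by a summation over the relative Harder--Narasimhan
filtration. This last argument, and the use of \cite{ap06} together with
\cite{bm14}, are taken from Y.~Liu \cite{liu21}, who follows an idea of Toda.
Relative forms of tilt-stability were also studied by Sun \cite{sun22}.

\subsection{Plan of the paper}
Section \ref{prel} reviews stability on surfaces and threefolds, states the
main theorem, and reduces it to a weaker inequality. Section \ref{prep}
contains the tools concerning families over a curve. The two steps above are
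carried out in Section \ref{proof}. Appendix \ref{app} treats the example of a
surface bundle.

\begin{NaC}
Varieties are connected and defined over $\bC$.
\begin{itemize}
\item $D^b(Y)$ is the bounded derived category of coherent sheaves on $Y$, and
all functors are derived.
\item $\cH^j_\cA$ denotes cohomology with respect to a heart $\cA$, and
$\cH^j$ the cohomology sheaf. HN stands for Harder--Narasimhan.
\item A point of the upper half plane $\bH$ is written
$z=\beta+i\sqrt3\,\alpha$ with $\alpha>0$. We call $z$ \emph{rational} if
$\beta,\alpha^2\in\bQ$.
\item ``For general $c\in C$'' means for all but finitely many closed points.
\end{itemize}
\end{NaC}

\section{Preliminaries}\label{prel}

Let $Y$ be a smooth projective variety of dimension $n$, with an ample divisor
$H$ and a class $B_0\in\NS(Y)_\bR$. Put $\ch^\beta:=e^{-B_0-\beta H}\ch$. The
slope $H^{n-1}\ch_1^\beta/\ch_0$, taken to be $+\infty$ on torsion sheaves,
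defines a torsion pair on $\Coh(Y)$. The class $\cT_Y$ consists of the sheaves
whose HN slopes are all positive, and $\cF_Y$ of those whose HN slopes are all
non-positive. The tilted heart is
\[
\Coh^\beta(Y):=\langle\cF_Y[1],\cT_Y\rangle .
\]

\subsection{Stability conditions on surfaces}
On a surface $S$ we write $h,b$ for $H,B_0$, and we assume that $b$ is
rational. For $G\in D^b(S)$ let $v(G)=(v_0,v_1,v_2)$, where
$v_j=h^{2-j}(e^{-b}\ch(G))_j$. Set
\[
Z_z(G):=-\int_Se^{-b-zh}\ch(G)=-v_2+v_1z-\tfrac12v_0z^2,\qquad
\overline\Delta(v):=v_1^2-2v_0v_2 .
\]
We also write $Z_z(v)$ for $Z_z(G)$. Note that
$\Im Z_z(v)=\sqrt3\,\alpha(v_1-\beta v_0)$, and that $\overline\Delta$ takes
values in a discrete subgroup of $\bQ$. The following facts are standard; see
\cite{ab13}, \cite[\S9]{bri08}, \cite{maci14}, \cite[Appendix A]{bms16} and
\cite[\S6]{ms17}.

\begin{thm}\label{surface}
The pairs $\sigma_z=(Z_z,\Coh^\beta(S))$, $z\in\bH$, form a continuous family
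of stability conditions, and $\sigma_z$-semistable objects satisfy
$\overline\Delta\ge0$. Let $v$ be the class of an object which is semistable
for some $\sigma_z$.
\begin{enumerate}
\item There is a locally finite set of disjoint \emph{walls} in $\bH$. It
consists of semicircles with rational center on $\bR$ and rational squared
radius, together with the line $\beta=v_1/v_0$ if $v_0\ne0$. Call the walls and
the components of their complement (the chambers) \emph{cells}. An object of
class $v$ which is semistable at one point of a cell is semistable on the
closure of that cell in $\bH$.
\item Let $z_0\in\bH$ and let $z$ be sufficiently close to $z_0$. For every
$\sigma_{z_0}$-semistable object $G$ of class $v$, the $\sigma_z$-HN factors of
$G$ are $\sigma_{z_0}$-semistable of the same phase as $G$. If there are at
least two of them, each has discriminant less than $\overline\Delta(v)$.
\item If $v_0=0$ and $v_1>0$, the walls lie in a bounded set. In the unbounded
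chamber, the semistable objects of class $v$ in $\Coh^\beta(S)$ are sheaves.
\end{enumerate}
\end{thm}

In particular, rational points are dense in every cell. Let $\cP_z$ be the
slicing of $\sigma_z$, so that $\cP_z(0,1]=\Coh^\beta(S)$. If $G\in\cP_z(1)$,
then $\cH^0(G)$ has finite support and $h\ch_1^\beta(\cH^{-1}(G))=0$.

If $z$ is rational, the image of $Z_z$ is a lattice in $\bC$. If moreover
$\cP_z(\phi)\neq0$, then $\Im(e^{-i\pi\phi}Z_z)$ has discrete image, and hence
the heart $\cP_z(\phi,\phi+1]$ is noetherian \cite[Proposition 5.0.1]{ap06}.

\subsection{The BG type inequality on threefolds}
Let $X$ be a smooth projective threefold, with $H$ and $B_0$ as above. Put
\[
N_z:=H\ch_2^\beta-\tfrac12\alpha^2H^3\ch_0,\qquad
\nu_{\alpha,\beta}:=\frac{N_z}{H^2\ch_1^\beta},
\]
with $\nu_{\alpha,\beta}=+\infty$ when the denominator vanishes. A non-zero
object $E\in\Coh^\beta(X)$ is \emph{$\nu_{\alpha,\beta}$-semistable} if
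$\nu_{\alpha,\beta}(I)\le\nu_{\alpha,\beta}(E)$ for all subobjects $I\ne0$. It
is \emph{stable} if $\nu_{\alpha,\beta}(I)<\nu_{\alpha,\beta}(E/I)$ for all
proper subobjects $I\neq0$.

\begin{conj}[{\cite[Conjecture 1.3.1]{bmt14}}]\label{conj}
Every $\nu_{\alpha,\beta}$-semistable object $E$ with
$\nu_{\alpha,\beta}(E)=0$ satisfies
\[
\ch_3^\beta(E)\le\tfrac16\alpha^2H^2\ch_1^\beta(E).
\]
\end{conj}

\begin{thm}\label{main}
Let $X=S\times C$ be the product of a smooth projective surface and a smooth
projective curve. Then Conjecture \ref{conj} holds for every ample divisor $H$
on $X$, every $B_0\in\NS(X)_\bR$, and all $\alpha>0$ and $\beta\in\bR$.
\end{thm}

\subsection{Reduction theorem}
The central charge of \cite{bmt14} is
\begin{equation}\label{W}
W_z:=-\int_Xe^{-B_0-zH}\ch
=\Bigl(\tfrac32\alpha^2H^2\ch_1^\beta-\ch_3^\beta\Bigr)+i\sqrt3\,\alpha N_z .
\end{equation}
We use the reduction to small $\alpha$ of \cite{mac14, bms16} in the following
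form.

\begin{thm}\label{reduction}
Fix $(X,H)$. Suppose that $\Re W_z(E)\ge0$ whenever $B_0$ and $z$ are rational
and $E$ is $\nu_{\alpha,\beta}$-semistable with $\nu_{\alpha,\beta}(E)=0$. Then
Conjecture \ref{conj} holds for all $B_0$, $\alpha$ and $\beta$.
\end{thm}

\begin{proof}
First let $B_0$ be rational. For an object $E$, let $(0,\bar\beta)$ be the end
point of the curve $\{N_z(E)=0,\ H^2\ch_1^\beta(E)>0\}$ in the
$(\alpha,\beta)$-plane. By \cite[Theorem 5.4]{bms16} and
\cite[Theorem 3.20]{pt19}, the conjecture follows if
$\ch_3^{\bar\beta}(E)\le0$ for every $E$ which is $\nu_{\alpha,\beta}$-stable at
all points of this curve close to $(0,\bar\beta)$. Rational points are dense in
the curve. At those close to the end point, our assumption gives
$\ch_3^\beta(E)\le\frac32\alpha^2H^2\ch_1^\beta(E)$. Letting $\alpha\to0$ gives
the required inequality. The conjecture for rational $B_0$ implies it for real
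$B_0$, by the openness of tilt-stability \cite[Proposition B.5]{bms16}; see
\cite[\S2.3]{llpz26}.
\end{proof}

\section{Preparation for the Main Theorem}\label{prep}

In this section and the next, $X=S\times C$, with projections $p\colon X\to S$
and $\pi\colon X\to C$. Let $F$ be the class of a fiber of $\pi$, and
$i_c\colon S\to X$ the inclusion of the fiber over $c\in C$. We fix an ample
divisor $H$ and a class $B_0\in\NS(X)_\bQ$. On $S$ we use the numerical classes
$h:=i_c^*H$ and $b:=i_c^*B_0$. For $E\in D^b(X)$ put $E_c:=i_c^*E$ and
$v(E):=v(E_c)$, which does not depend on $c$. For a divisor $D$ on $C$ we write
$E(D):=E\otimes\pi^*\cO_C(D)$.

An object is \emph{vertical} if it is supported on finitely many fibers of
$\pi$. The class of a vertical object $T$ is a sum of classes $[i_{c*}G]$.
Since the fibers have trivial normal bundle, this gives
\begin{equation}\label{vertical}
-\int_Xe^{-\zeta}\ch(T)=Z_z(p_*T)
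\quad\text{for all }\zeta\in\NS(X)_\bC\text{ with }i_c^*\zeta=b+zh .
\end{equation}

A \emph{model} of $E$ is an object $E'$ isomorphic to $E$ over a dense open
subset of $C$. Such an isomorphism extends to a morphism $E\to E'(D)$ for a
suitable effective divisor $D$, and the cone of this morphism is vertical. In
particular $[E]-[E']$ is a sum of classes of vertical objects.

\subsection{Families over a curve}
Fix an ample divisor $D_0$ on $C$.

\begin{thm}[{\cite[Theorem 2.6.1, Corollaries 3.1.3 and 3.3.3]{ap06}}]\label{AP}
Let $\cA$ be the heart of a bounded t-structure on $D^b(S)$, and assume that
$\cA$ is noetherian. Then
\[
\cA_C:=\{E\in D^b(X): p_*(E(nD_0))\in\cA\text{ for all }n\gg0\}
\]
is noetherian, and is the heart of a bounded t-structure which is local over
$C$. In particular, its vertical objects form a Serre subcategory. An object
$E\in D^b(X)$ satisfies $E_c\in\cA$ for all $c\in C$ if and only if it lies in
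$\cA_C$ and has no non-zero vertical subobject.
\end{thm}

We call an object as in the last sentence \emph{$\cA$-flat}. We have
$\Coh(S)_C=\Coh(X)$. The theorem has three immediate consequences.

\begin{itemize}
\item[(a)] Every object of $\cA_C$ has a maximal vertical subobject, and the
quotient is $\cA$-flat. So its general fiber lies in $\cA$. Hence
$\cH^j_{\cA_C}(E)_c\cong\cH^j_\cA(E_c)$ for $E\in D^b(X)$ and general $c$.
\item[(b)] If $T\in\cA_C$ is vertical, then $T(nD_0)\cong T$, so $p_*T\in\cA$.
\item[(c)] Let $\cA'$ be the tilt of $\cA$ at a torsion pair $(\cT,\cF)$, and
assume that $\cA'$ is noetherian. Then
$\cA'_C\subset\langle\cA_C[1],\cA_C\rangle$. So $\cA'_C$ is the tilt of $\cA_C$
at the torsion pair
\[
(\cT_C,\cF_C):=(\cA_C\cap\cA'_C,\ \cA_C\cap\cA'_C[-1]).
\]
The class $\cT_C$ increases with $\cT$. By (a), the general fiber of an object
of $\cT_C$ (resp.\ $\cF_C$) lies in $\cT$ (resp.\ $\cF$).
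\end{itemize}

\begin{defin}
A \emph{$z$-semistable family} of phase $\phi\in(0,1]$ is a non-zero object
$E\in D^b(X)$ with $E_c\in\cP_z(\phi)$ for all $c\in C$.

For any $E\in D^b(X)$ with $Z_z(v(E))\ne0$ and any $\zeta\in\NS(X)_\bC$ with
$i_c^*\zeta=b+zh$, we put
\[
\ell(\zeta;E):=\Im\frac{\int_Xe^{-\zeta}\ch(E)}{Z_z(v(E))},\qquad
\ell_z(E):=\ell(B_0+zH;E)=-\Im\frac{W_z(E)}{Z_z(v(E))}.
\]
\end{defin}

The number $\ell(\zeta;E)$ is unchanged if we shift $E$, replace $E$ by $E(D)$,
or add a real multiple of $F$ to $\zeta$. The next two lemmas are variants of
results in \cite[\S4]{ap06} and \cite[\S\S3--4]{liu21}.

\begin{lem}\label{relHN}
Let $z$ be rational and let $E\ne0$ be $\Coh^\beta(S)$-flat. Then there are a
filtration $0=E_0\subset\dots\subset E_n=E$ in $\Coh^\beta(S)_C$ and numbers
$1\ge\phi_1>\dots>\phi_n>0$ such that each $G_j:=E_j/E_{j-1}$ is non-zero and
$\Coh^\beta(S)$-flat, with general fiber in $\cP_z(\phi_j)$.
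\end{lem}

\begin{proof}
There are only countably many $\phi\in[0,1]$ with $\cP_z(\phi)\ne0$. For each
of them, apply (c) to the torsion pair $(\cP_z(\phi,1],\cP_z(0,\phi])$, and let
$E_{>\phi}\subset E$ be the torsion part. These subobjects are nested. For
general $c$, the fiber $(E_{>\phi})_c$ is the part of the HN filtration of
$E_c$ with phases $>\phi$. As $C$ is uncountable, we can choose a point $c$ at
which this holds for all these $\phi$ at once.

Let $\phi_1>\dots>\phi_n$ be the HN phases of $E_c$, and put $\phi_{n+1}:=0$.
The object $E_{>\phi_1}$ has zero fiber at $c$, so it is vertical, hence zero.
For $0\le j\le n$, let $E_j\subset E$ be the preimage of the maximal vertical
subobject of $E/E_{>\phi_{j+1}}$. Then $G_j\subset E/E_{j-1}$ has no non-zero
vertical subobject, so it is flat. Its general fiber lies in
$\cP_z(\phi_{j+1},\phi_j]$ and has the same class as the $j$-th HN factor of
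$E_c$. Therefore it lies in $\cP_z(\phi_j)$.
\end{proof}

\begin{lem}\label{model}
Let $z$ be rational and let $E\ne0$ be $\Coh^\beta(S)$-flat, with general fiber
in $\cP_z(\phi)$. Then $E$ has a model which is a $z$-semistable family. Every
such model $E'$ satisfies $\ell_z(E')\le\ell_z(E)$.
\end{lem}

\begin{proof}
Let $\cA:=\cP_z(\phi-1,\phi]$. By (a), the objects $\cH^j_{\cA_C}(E)$ with
$j\ne0$ are vertical. So the quotient of $\cH^0_{\cA_C}(E)$ by its maximal
vertical subobject is an $\cA$-flat model of $E$. Its fibers lie in $\cA$ and
have class $v(E)$, so they lie in $\cP_z(\phi)$.

Now let $E'$ be any $z$-semistable model. After replacing $E'$ by some $E'(D)$,
we have a morphism $E\to E'$ in $\Coh^\beta(S)_C$ with vertical kernel and
cokernel. The kernel is zero because $E$ is flat. Let $T$ be the cokernel, and
choose an effective divisor $D'$ such that the natural map $T(-D')\to T$ is
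zero. Then $T$ is a quotient of $Q:=E'/E'(-D')$, which is an iterated extension
of objects $i_{c*}E'_c$. By (b), $p_*T$ is a quotient of $p_*Q\in\cP_z(\phi)$
in $\Coh^\beta(S)$. Hence $p_*T\in\cP_z[\phi,1]$, and \eqref{vertical} gives
\[
\ell_z(E)-\ell_z(E')=\Im\frac{Z_z(p_*T)}{Z_z(v(E))}\ge0 .\qedhere
\]
\end{proof}

The case $\xi=0$ of the next lemma is the Positivity Lemma
\cite[Lemma 3.3]{bm14}.

\begin{lem}\label{BM}
Let $z$ be rational and let $E$ be a $z$-semistable family. For every
$\xi\in\NS(X)_\bR$ with $i_c^*\xi=0$, we have
\[
\ell\bigl(p^*(b+zh)+\xi;E\bigr)\ge0 .
\]
\end{lem}

\begin{proof}
Let $\phi$ be the phase of $E$. By Theorem \ref{AP} we have
$p_*(E(nD_0))\in\cP_z(\phi-1,\phi]$ for $n\gg0$. The
Grothendieck--Riemann--Roch theorem then gives
\[
\ell\bigl(p^*(b+zh);E\bigr)=-\Im\frac{Z_z(p_*(E(nD_0)))}{Z_z(v(E))}\ge0 .
\]

For the general case we may assume by continuity that $\xi$ is rational. Then
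$\xi=c_1(M)/m$ for an integer $m>0$ and a line bundle $M$ with
$M_c\in\Pic^0(S)$ for all $c$. This line bundle defines a morphism
$C\to\Pic^0(S)$. Let $g\colon C'\to C$ be a connected component of the pull-back
of the multiplication by $m$ on $\Pic^0(S)$. Up to a line bundle from $C'$, we
have $(\id\times g)^*M\cong M'^{\otimes m}$, where $M'$ is a family of line
bundles in $\Pic^0(S)$. As $\sigma_z$ is invariant under $\Pic^0(S)$, the object
$E':=(\id\times g)^*E\otimes M'^{-1}$ is a $z$-semistable family over $C'$.
Hence
\[
\deg(g)\,\ell\bigl(p^*(b+zh)+\xi;E\bigr)=\ell\bigl(p^*(b+zh);E'\bigr)\ge0 .
\qedhere
\]
\end{proof}

\subsection{Two torsion pairs}
In this subsection $z$ is rational. We have two tilts of $\Coh(X)$:
\[
\cB:=\Coh^\beta(X)=\langle\cF[1],\cT\rangle,\qquad
\cB':=\Coh^\beta(S)_C=\langle\cF'[1],\cT'\rangle .
\]
Here $(\cT,\cF)=(\cT_X,\cF_X)$, and $(\cT',\cF')$ is obtained from
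$(\cT_S,\cF_S)$ by (c). To pass from one to the other, put
\[
L_s:=(1-s)H+sF,\qquad \mu_s:=\frac{HL_s\ch_1^\beta}{\ch_0}\qquad(0\le s\le1).
\]
We denote by $\mu_s^+$ and $\mu_s^-$ the largest and smallest HN slopes of a
torsion-free sheaf. For rational $s$, a $\mu_s$-semistable torsion-free sheaf
satisfies the Bogomolov inequality
\begin{equation}\label{bog}
H\bigl((\ch_1^\beta)^2-2\ch_0\ch_2^\beta\bigr)\ge0 .
\end{equation}
This is \cite[Theorem 3.2]{lan04}, which applies because $H$ and $L_s$ are nef
and $HL_s$ is numerically non-trivial. Changing the polarization as in the next
proof is also a device used in \cite{lan04}.

\begin{lem}\label{segment}
Let $M\ne0$ be a torsion-free sheaf with $\mu_s^+(M)\le0\le\mu_t^-(M)$ for some
rational $s,t\in[0,1]$. Then $N_z(M)<0$.
\end{lem}

\begin{proof}
The pairs $(\mu_0(K),\mu_1(K))$, for $0\ne K\subset M$, lie in
$\frac1m\mathbb{Z}^2$ for some $m$, and both coordinates are bounded above. So
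finitely many of these pairs dominate all the others. Hence
$r\mapsto\mu_r^+(M)$ is, on $[0,1]$, the maximum of finitely many affine
functions with rational coefficients. It is non-positive at $s$ and
non-negative at $t$, so it has a rational zero $r$.

Let $K\subset M$ be the first HN factor for $\mu_r$. Then
$HL_r\ch_1^\beta(K)=0$. Since $L_r\not\equiv0$ and $HL_r^2\ge0$, the Hodge index
theorem gives $H\ch_1^\beta(K)^2\le0$. By \eqref{bog} we get
$H\ch_2^\beta(K)\le0$, so $N_z(K)<0$. If $K\ne M$, then $M/K$ is torsion-free
and $\mu_r^+(M/K)\le0\le\mu_t^-(M/K)$. We conclude by induction on the rank.
\end{proof}

\begin{lem}\label{mixed}
Let $M$ be a sheaf satisfying one of the following conditions:
\begin{enumerate}
\item $M\in\cF\cap\cT'$;
\item $M\in\cT\cap\cF'$;
\item $M\in\cF'$ and $HF\ch_1^\beta(M)=0$.
\end{enumerate}
Then $N_z(M)\le0$. If equality holds, then $M=0$ in case (1), and $M$ is
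vertical in cases (2) and (3).
\end{lem}

\begin{proof}
By restricting to a general fiber, we see that $HF\ch_1^\beta$ is non-negative
on $\cT'$ and non-positive on $\cF'$. In case (1), a non-zero $M$ is therefore
torsion-free with $\mu_0^+(M)\le0\le\mu_1^-(M)$, and Lemma \ref{segment}
applies.

Now let $M\in\cF'$, and let $T\in\cF'$ be its torsion subsheaf. The general
fiber of $T$ is a torsion sheaf in $\cF_S$, so $T$ is vertical. By (b) we have
$p_*T[1]\in\Coh^\beta(S)$, and so $N_z(T)\le0$ by \eqref{vertical}. If
$M/T\ne0$, then $\mu_1^+(M/T)\le0$. Moreover $\mu_0^-(M/T)>0$ in case (2), and
$\mu_1^-(M/T)=0$ in case (3). Lemma \ref{segment} gives $N_z(M/T)<0$.
\end{proof}

\begin{lem}\label{phase one}
A $z$-semistable family $E$ of phase $1$ satisfies $N_z(E)>0$. Equivalently,
$\ell_z(E)>0$.
\end{lem}

\begin{proof}
We have $E\in\cB'$. The ordinary restriction of $\cH^0(E)$ to the fiber over
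any $c$ is $\cH^0(E_c)$, which has finite support. So $\cH^0(E)$ has dimension
at most one, and $N_z(\cH^0(E))\ge0$, with equality only if it has finite
support. By Lemma \ref{mixed} (3), $N_z(\cH^{-1}(E))\le0$, with equality only
if $\cH^{-1}(E)$ is vertical. As $E$ is not vertical, we get $N_z(E)>0$. The
second form follows from \eqref{W} and $Z_z(v(E))\in\bR_{<0}$.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

\subsection{Fiberwise semistable case}
We first prove a positivity statement for an arbitrary polarization.

\begin{thm}\label{positivity}
Let $z_*=\beta_*+i\sqrt3\,\alpha_*$ be rational. Let $E\ne0$ be
$\Coh^{\beta_*}(S)$-flat, with $\sigma_{z_*}$-semistable general fiber. Then
$\ell_{z_*}(E)\ge0$.
\end{thm}

\begin{proof}
Put $v:=v(E)$. We argue by induction on $\overline\Delta(v)\geq 0$: we assume
that the theorem holds, at all rational points, for objects of smaller
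discriminant. By Lemma \ref{model} we may assume that $E$ is a
$z_*$-semistable family, and by Lemma \ref{phase one} that its phase is less
than $1$. Then $z_*$ lies in
\[
\bD:=\{z\in\bH:\Im Z_z(v)>0\}=\{z\in\bH: v_1-\beta v_0>0\}.
\]
If $v_0=0$, then $\bD=\bH$. Otherwise $\bD$ is a quadrant with vertex
$\mu:=v_1/v_0$. In both cases $\bD$ is a union of cells for $v$. For every model
$E'$ of $E$, the function $z\mapsto\ell_z(E')$ is harmonic on $\bD$, being the
imaginary part of a holomorphic function. Define
\[
\Omega:=\{z\in\bD: E\text{ has a model which is a $z$-semistable family}\}.
\]

\smallskip\noindent
\emph{Step 1: a superharmonic function.}
By Theorem \ref{surface} (1), a $z$-semistable model remains semistable on the
closure in $\bD$ of the cell of $z$. Its phase stays in $(0,1)$ there, because
$\Im Z_z(v)>0$ on $\bD$. So $\Omega$ is a union of cells and is closed in $\bD$.
For $z\in\Omega$ put
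\[
u(z):=\ell_z(E'),\qquad E'\text{ a $z$-semistable model of }E .
\]
This does not depend on $E'$. For rational $z$ this follows from Lemma
\ref{model}, and in general from the density of rational points in the cell of
$z$. The function $u$ is continuous on the closure in $\bD$ of each cell of
$\Omega$. By local finiteness it is continuous on $\Omega$. We will show that
$u\ge0$.

Let $z_0\in\Omega$ and let $E'$ be a $z_0$-semistable model. All fibers of $E'$
have the same phase in $(0,1)$. By the continuity of $\sigma_z$, they all lie in
$\cP_z(0,1]$ when $z$ is close to $z_0$. Lemma \ref{model} therefore gives
\begin{equation}\label{touch}
u(z)\le\ell_z(E')\ \text{ for all }z\in\Omega\text{ near }z_0,
\qquad u(z_0)=\ell_{z_0}(E'),
\end{equation}
first for rational $z$ and then for all $z$ by continuity.

\smallskip\noindent
\emph{Step 2: $u\ge0$ on the boundary of $\Omega$ in $\bD$.}
This boundary is a union of semicircular walls, each adjacent to a chamber
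disjoint from $\Omega$. By continuity it is enough to treat a rational point
$z_0$ of such a wall. Let $E'$ be a $z_0$-semistable model. Choose a rational
point $z\notin\Omega$ close to $z_0$ and with the same real part. Then
$\sigma_z$ and $\sigma_{z_0}$ have the same heart, so Lemma \ref{relHN} applies
to $E'$ at $z$. Let $G_1,\dots,G_n$ be the factors. Since $z\notin\Omega$, Lemma
\ref{model} shows that $n\ge2$.

By Theorem \ref{surface} (2), the general fibers of the $G_j$ are
$\sigma_{z_0}$-semistable, of the same phase as the fibers of $E'$ and of smaller
discriminant. The induction hypothesis gives $\ell_{z_0}(G_j)\ge0$. Hence
\[
u(z_0)=\sum_{j=1}^n\frac{|Z_{z_0}(v(G_j))|}{|Z_{z_0}(v)|}\,\ell_{z_0}(G_j)\ge0 .
\]

\smallskip\noindent
\emph{Step 3: behavior at the boundary of $\bD$.}
Let $x$ be a boundary point of $\bD$ in the Riemann sphere which lies in the
closure of $\Omega$. We claim that, as $z\to x$ in $\Omega$,
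\begin{equation}\label{boundary}
\begin{cases}
u(z)\ge-\kappa\,|z-\mu|^{-1}\text{ for a constant }\kappa
&\text{if }v_0\ne0\text{ and }x=\mu,\\
\liminf u(z)\ge0&\text{otherwise.}
\end{cases}
\end{equation}

Suppose first that $x\in\bH$, so that $v_0\neq0$ and $\Re x=\mu$. Near $x$, the
set $\Omega$ coincides with the chamber of $\bD$ adjacent to the wall
$\beta=\mu$. Let $E'$ be a semistable model in this chamber. Then $E'$ or
$E'[1]$ is a semistable family of phase $1$ along the whole wall. By Lemma
\ref{phase one} and continuity, $u(z)\to\ell_x(E')\ge0$.

Next, for any $x\in\bR$ define
\[
\zeta_x(z):=B_0+xH+(z-x)p^*h,\qquad
\delta_x(z):=\int_X\bigl(e^{-B_0-zH}-e^{-\zeta_x(z)}\bigr)\ch(E).
\]
Then $\delta_x$ is a polynomial with real coefficients, and $\delta_x(x)=0$. By
\eqref{vertical}, it does not change when $E$ is replaced by a model. The class
$\zeta_x(z)-p^*(b+zh)$ is real and restricts to zero on the fibers. So Lemma
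\ref{BM} gives $\ell(\zeta_x(z);E')\ge0$ whenever $z$ is rational and $E'$ is a
$z$-semistable model. Using continuity once more, we obtain
\begin{equation}\label{lower}
u(z)\ge\Im\frac{\delta_x(z)}{Z_z(v)}\qquad\text{for all }z\in\Omega .
\end{equation}
The real polynomial $Z_z(v)$ has degree at most two, and its derivative is
$v_1-v_0z$. So it can have a multiple root at $x$ only if $v_0\ne0$ and $x=\mu$.
In that case $\delta_x(z)/Z_z(v)$ has at most a simple pole at $x$. In every
other case it is regular at $x$, with a real value. This proves
\eqref{boundary} for $x\in\bR$.

It remains to consider the point $\infty$. If $v_0\ne0$, we use \eqref{lower}
with $\delta_0$. Since $(p^*h)^3=0$, we have
\[
\frac{\delta_0(z)}{Z_z(v)}=\frac{H^3}{3h^2}\,z+\lambda+O(|z|^{-1}),
\qquad\lambda\in\bR .
\]
If $v_0=0$, let $E'$ be a semistable model in the unbounded chamber. By Theorem
\ref{surface} (3) its fibers are sheaves. So $E'$ is a sheaf of rank zero, and
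$H^2\ch_1(E')\ge0$. For large $|z|$, the number $u(z)$ is the imaginary part of
\[
-\frac{W_z(E')}{Z_z(v)}=\frac{H^2\ch_1(E')}{2v_1}\,z+\lambda+O(|z|^{-1}),
\qquad\lambda\in\bR .
\]
In both cases the coefficient of $z$ is non-negative. This completes the proof
of \eqref{boundary}.

\smallskip\noindent
\emph{Step 4: the minimum principle.}
If $v_0=0$, put $w:=0$. If $v_0\ne0$, write the points of the quadrant $\bD$ as
$z=\mu+re^{i(\theta_0+\theta)}$ with $\theta_0$ fixed and $|\theta|<\pi/4$, and
put
\[
w(z):=r^{-3/2}\cos(3\theta/2)\ \ge\ \cos(3\pi/8)\,r^{-3/2}.
\]
In both cases $w$ is harmonic and non-negative on $\bD$. Let $\epsilon>0$ and
$f:=u+\epsilon w$. By \eqref{boundary}, we have $\liminf f\ge0$ at every
boundary point of $\bD$ in the closure of $\Omega$.

Suppose that $f$ takes a negative value. Then it attains its minimum on a
non-empty compact set $K\subset\Omega$. By Step 2, $K$ lies in the interior of
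$\Omega$. Let $z_0\in K$ and let $E'$ be a $z_0$-semistable model. By
\eqref{touch}, the harmonic function $\ell_z(E')+\epsilon w(z)$ has a local
minimum at $z_0$, so it is constant near $z_0$. By \eqref{touch} again,
$f\le f(z_0)$ near $z_0$. Thus the non-empty compact set $K$ is open in $\bC$,
which is absurd. Hence $f\ge0$. Letting $\epsilon\to0$, we get
$\ell_{z_*}(E)=u(z_*)\ge0$.
\end{proof}

\subsection{Comparison of the two hearts}
From now on we fix a rational point $z$ and write $N:=N_z$.

\begin{prop}\label{comparison}
Let $E\in\cB$ be $\nu_{\alpha,\beta}$-semistable with
$\nu_{\alpha,\beta}(E)=0$. Then there is an exact sequence
$0\to E'\to E\to V\to0$ in $\cB$ with the following properties.
\begin{enumerate}
\item $E'\in\cB'$, $N(E')=0$ and $\Re W_z(V)\ge0$.
\item Every subobject $A\subset E'$ in $\cB'$ satisfies $N(A)\le0$.
\item $E'$ is $\Coh^\beta(S)$-flat.
\end{enumerate}
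\end{prop}

\begin{proof}
By assumption,
\begin{equation}\label{ss}
H^2\ch_1^\beta(I)>0\ \text{ and }\ N(I)\le0\quad
\text{for every subobject }0\ne I\subset E\text{ in }\cB .
\end{equation}
Since $N(E)=0$, every quotient of $E$ in $\cB$ has $N\ge0$.

(1) Let $K$ be the $\cT'$-part of $\cH^{-1}(E)$, and let $K'/K$ be the
$\cT$-part of $\cH^{-1}(E)/K$. Then $K\in\cF\cap\cT'$ and
$K'/K\in\cT\cap\cF'$. Both $K'$ and $\cH^{-1}(E)/K'$ lie in $\cF$, so $K'[1]$ is
a subobject of $E$ in $\cB$. Hence
\[
N(K)+N(K'/K)\ge0 .
\]
Lemma \ref{mixed} forces $K=0$, that is, $\cH^{-1}(E)\in\cF'$.

Similarly, let $J$ be the $\cT'$-part of $\cH^0(E)$, let $J'$ be the $\cT$-part
of $J$, and put $V:=\cH^0(E)/J$. Then $J/J'\in\cF\cap\cT'$ and
$V\in\cT\cap\cF'$. Since $J'\in\cT$, the sheaf $\cH^0(E)/J'$ is a quotient of
$E$ in $\cB$. Hence
\[
N(J/J')+N(V)\ge0 .
\]
By Lemma \ref{mixed}, $J=J'$, and $V$ is vertical with $N(V)=0$. Thus $E\to V$
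is surjective in $\cB$. Its kernel $E'$ has
$\cH^{-1}(E')=\cH^{-1}(E)\in\cF'$ and $\cH^0(E')=J\in\cT'$. So $E'\in\cB'$ and
$N(E')=0$. By (b) and \eqref{vertical}, the object $p_*V[1]$ lies in
$\Coh^\beta(S)$ and has real central charge. Therefore
$W_z(V)=Z_z(p_*V)\ge0$.

(2) Let $0\to A\to E'\to Q\to0$ be exact in $\cB'$. The objects $A$ and $Q$ have
cohomology sheaves only in degrees $-1$ and $0$, so their $\cB$-cohomology lies
in degrees $-1,0,1$. We have
\[
\cH^1_\cB(A)=M_1[1],\qquad \cH^{-1}_\cB(Q)=M_2 ,
\]
where $M_1\in\cF\cap\cT'$ is the quotient of $\cH^0(A)$ by its $\cT$-part, and
$M_2\in\cT\cap\cF'$ is the $\cT$-part of $\cH^{-1}(Q)$. As $E'\in\cB$, the long
exact sequence gives $\cH^{-1}_\cB(A)=0$ and an exact sequence
\[
0\to M_2\to\cH^0_\cB(A)\to I\to0
\]
with $I\subset E'\subset E$ in $\cB$. By \eqref{ss} and Lemma \ref{mixed},
\[
N(A)=N(I)+N(M_2)+N(M_1)\le0 .
\]

(3) Let $A\subset E'$ be a vertical subobject in $\cB'$. The vertical sheaf
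$\cH^{-1}(A)$ embeds in the torsion-free sheaf $\cH^{-1}(E')$, so it is zero and
$A$ is a sheaf. By (b), \eqref{vertical} and (2), the sheaf $p_*A$ lies in
$\Coh^\beta(S)$ and has $\Im Z_z\le0$. So it lies in $\cP_z(1)$, and $A$ has
finite support. Then $A\in\cB$, and the image of $A\to E'$ in $\cB$ has
$H^2\ch_1^\beta=0$. By \eqref{ss} this morphism is zero. Hence $A=0$, and $E'$
is flat by Theorem \ref{AP}.
\end{proof}

\subsection{General case}

\begin{proof}[Proof of Theorem \ref{main}]
Let $B_0$ and $z$ be rational, and let $E$ be $\nu_{\alpha,\beta}$-semistable
with $\nu_{\alpha,\beta}(E)=0$. By Theorem \ref{reduction}, we have to show that
$\Re W_z(E)\ge0$. Take $E'$ as in Proposition \ref{comparison}. It suffices to
show that $\Re W_z(E')\ge0$, and we may assume that $E'\neq0$.

Let $0=E_0\subset\dots\subset E_n=E'$ be the filtration of Lemma \ref{relHN},
with factors $G_j$ and phases $\phi_j$. By Proposition \ref{comparison},
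\begin{equation}\label{partial}
\Im W_z(E_j)\le0\ \text{ for all }j,\qquad \Im W_z(E_n)=0 .
\end{equation}
If $\phi_1=1$, then every fiber of the flat object $G_1=E_1$ has real central
charge, and so lies in $\cP_z(1)$. Lemma \ref{phase one} then contradicts
\eqref{partial}. Hence all $\phi_j$ lie in $(0,1)$, and the numbers
$t_j:=\cot(\pi\phi_j)$ satisfy $t_1<\dots<t_n$.

Theorem \ref{positivity} says that $\Im\bigl(e^{-i\pi\phi_j}W_z(G_j)\bigr)\le0$,
that is,
\[
\Re W_z(G_j)\ge t_j\Im W_z(G_j).
\]
Summing by parts and using \eqref{partial}, we obtain
\[
\Re W_z(E')\ge\sum_{j=1}^nt_j\Im W_z(G_j)
=\sum_{j=1}^{n-1}(t_j-t_{j+1})\Im W_z(E_j)\ge0 .\qedhere
\]
\end{proof}

\appendix
\section{Counter-example for a surface bundle}\label{app}

The following is an instance of the phenomenon found in \cite{sch17, ms19}. We
verify it directly.

\begin{prop}
There is a Zariski locally trivial fibration $X\to\bP^1$, with a del Pezzo
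surface as fiber, on which Conjecture \ref{conj} fails.
\end{prop}

\begin{proof}
Let $X$ be the blow-up of $(\bP^1)^3$ along the curve
$\Sigma=\{(0,t,t):t\in\bP^1\}$. The third projection is Zariski locally trivial,
and its fiber is the blow-up of $\bP^1\times\bP^1$ at a point. The sheaf
$I_\Sigma(1,1,1)$ is globally generated, so $H:=-K_X$ is ample. We have
$H^3=38$. Take $B_0=0$ and $\beta=\frac12$.

Let $D\cong\bP^1\times\bP^1$ be the strict transform of
$\{0\}\times\bP^1\times\bP^1$. Then $\cO_D(H)=\cO_D(-D)=\cO(1,1)$, and therefore
\[
\bigl(\ch_0,\ H^2\ch_1^\beta,\ H\ch_2^\beta,\ \ch_3^\beta\bigr)(\cO_D)
=\bigl(0,\ 2,\ 0,\ \tfrac1{12}\bigr).
\]
So $\nu_{\alpha,\beta}(\cO_D)=0$, and $\cO_D$ violates the inequality of
Conjecture \ref{conj} when $\alpha<\frac12$.

Suppose that $\cO_D$ is not $\nu_{\alpha,\beta}$-semistable, and let $A$ be its
first HN factor. Then $A$ is a sheaf with $\nu_{\alpha,\beta}(A)>0$. If $A$ had
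rank zero, it would be a subsheaf of $\cO_D$, and these have
$\nu_{\alpha,\beta}\le0$. Hence $\ch_0(A)\ge1$ and $0<H^2\ch_1^\beta(A)\le2$. The
Bogomolov inequality for tilt-semistable objects \cite[Theorem 3.5]{bms16}
gives
\[
4\ge\bigl(H^2\ch_1^\beta(A)\bigr)^2\ge2H^3\ch_0(A)\cdot H\ch_2^\beta(A)
>\alpha^2\bigl(H^3\ch_0(A)\bigr)^2\ge(38\alpha)^2 .
\]
Thus $\cO_D$ is $\nu_{\alpha,\beta}$-semistable for $\alpha\ge\frac1{19}$, and
the conjecture fails for $\frac1{19}\le\alpha<\frac12$.
\end{proof}

\end{document}
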